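\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\br}{\mathbf{r}}

\title[The majorant problem for the squares]
{On the Hardy--Littlewood majorant problem\\ for the squares}
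\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the squares have the Hardy--Littlewood majorant property: for every $p\ge2$,
\[
\sup_{|a_n|\le1}\Big\|\sum_{n\le N}a_ne^{2\pi in^2\xi}\Big\|_{L^p(\TT)}
\le\mathbf C_p\Big\|\sum_{n\le N}e^{2\pi in^2\xi}\Big\|_{L^p(\TT)},
\]
where $\mathbf C_p$ does not depend on $N$. This follows from a weak type $L^4$ estimate without any loss, in which the coefficients are measured in the normalized $\ell^r$ norm for an arbitrary $r>2$. In particular, the inequality conjectured by Rudin for the squares holds for all $p<4$ once the normalized $\ell^2$ norm is replaced by the normalized $\ell^{2+\varepsilon}$ norm.
\end{abstract}

\maketitle

\section{Introduction}

Write $e(x)=e^{2\pi ix}$. A set $\mathbf B\subseteq\NN$ has the \emph{majorant property} at the exponent $p\ge2$ if
\begin{equation}\label{eq:maj}
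\sup_{|a_n|\le1}\Big\|\sum_{n\in\mathbf B\cap[1,N]}a_ne(n\xi)\Big\|_{L^p(\TT)}
\le\mathbf C_p\Big\|\sum_{n\in\mathbf B\cap[1,N]}e(n\xi)\Big\|_{L^p(\TT)}
\end{equation}
with a constant independent of $N$. Hardy and Littlewood \cite{HL} observed that every set has this property when $p$ is an even integer. For all other $p>2$ no constant works for all sets \cite{Ba}, and the best constant can grow like a power of $N$ \cite{GR,MS}.

The problem is therefore to decide which sets satisfy \eqref{eq:maj}. Green \cite{Gr} proved it for the primes and all $p\ge2$. Random sets were studied by Bourgain \cite{B1} and by Mockenhaupt and Schlag \cite{MS}. Krause, Mirek and Trojan \cite{KMT} considered the deterministic sets $\{\lfloor h(n)\rfloor:n\in\NN\}$. They reached every $p\ge2$ for certain sets with $N^{1-o(1)}$ elements below $N$. For $h(n)=n^c$ with $c$ slightly larger than $1$, their Tomas--Stein argument stops at an exponent $p_c>2$. For polynomially sparse sets the small exponents are the hard ones. The parabola in $\ZZ^2$ was settled in this range only recently \cite{DFGGL}.

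The classical test case in $\ZZ$ is $h(n)=n^2$. Here \eqref{eq:maj} holds for $p>4$ by a theorem of Bourgain \cite{B2}. For $2<p<4$ it is the case of bounded coefficients in Rudin's conjecture \cite[\S4.6]{Ru} that
\begin{equation}\label{eq:rudin}
\Big\|\sum_{n\le N}a_ne(n^2\xi)\Big\|_{L^p(\TT)}\le C_p\Big(\sum_{n\le N}|a_n|^2\Big)^{1/2}.
\end{equation}
C\'ordoba \cite{Co} proved \eqref{eq:rudin} for positive decreasing coefficients; see \cite{CG} for a survey. For general coefficients, Lewko \cite{Lew} recently showed that the best constant at $p=4$ is $O((\log N)^{1/2})$, and $O((\log N)^{1/4})$ under GRH. The latter bound is sharp and is proved in \cite{Sh}. By interpolation, \eqref{eq:rudin} holds up to a factor $(\log N)^{(p-2)/(2p)}$. We know of no earlier bound without a loss for any $p\in(2,4)$, even when $a_n=\pm1$.

\subsection{Statement of the results}

\begin{theorem}\label{thm:1}
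For every $p\ge2$ there is a constant $\mathbf C_p$ such that for all $N\in\NN$ and all complex numbers $|a_n|\le1$ we have
\[
\Big\|\sum_{n\le N}a_ne(n^2\xi)\Big\|_{L^p(\TT)}\le\mathbf C_p\Big\|\sum_{n\le N}e(n^2\xi)\Big\|_{L^p(\TT)}.
\]
The same holds with $n^2$ replaced by any quadratic polynomial in $\ZZ[n]$.
\end{theorem}

We deduce this from an endpoint estimate.

\begin{theorem}\label{thm:2}
For every $r\in(2,\infty]$ there is a constant $C_r$ such that for all $N\in\NN$ and all complex numbers $a_n$ we have
\[
\Big\|\sum_{n\le N}a_ne(n^2\xi)\Big\|_{L^{4,\infty}(\TT)}\le C_rN^{1/2-1/r}\Big(\sum_{n\le N}|a_n|^r\Big)^{1/r}.
\]
Consequently the same bound holds in $L^p(\TT)$ for every $p<4$.
\end{theorem}

The space $L^{4,\infty}$ cannot be replaced by $L^4$, since the fourth moment has order $N^2\log N$ when $a_n=1$. Rudin's conjecture is the last assertion of Theorem \ref{thm:2} with $r=2$. We do not prove that case.

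\begin{corollary}\label{cor:3}
\textup{(i)} If $|a_n|=1$ for all $n$, then $\|\sum_{n\le N}a_ne(n^2\xi)\|_{L^1(\TT)}\gg\sqrt N$.

\textup{(ii)} If $|a_n|\le b_n$ with $(b_n)$ decreasing, and $2<p<4$, then
\[
\Big\|\sum_{n\le N}a_ne(n^2\xi)\Big\|_{L^p(\TT)}\ll_p\Big(\sum_{n\le N}b_n^2\Big)^{1/2}.
\]
\end{corollary}

Let us describe the proof. The fourth moment counts solutions of $xy=x'y'$ with the weight $a_{x+y}\overline{a_{x-y}}$. It splits into about $\log N$ quadrilinear forms $\Lambda_S$ of comparable size (Section \ref{sec:2}). For almost all $S$, the form $\Lambda_S$ is controlled by correlations with polynomial phases (Section \ref{sec:3}). This lets us approximate $a_{x+y}\overline{a_{x-y}}$ by an almost periodic function of the product $xy$, so accurately that the sum over all $S$ is bounded for the remainder (Section \ref{sec:4}). The almost periodic part carries the whole logarithm. It gives an exponential sum of divisor type, which lies in weak $L^2$ (Section \ref{sec:5}).

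Several ideas in Section \ref{sec:3} come from earlier work. Green and Sawhney \cite{GS} treated Type II sums in imaginary quadratic fields, which lead to very similar forms. They combined the concatenation theorem of Kravitz, Kuca and Leng \cite{KKL} with the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, and we follow this plan. We also need scales $S$ close to $\sqrt N$, where we use Bergelson's PET induction \cite{Be}. To get from nilsequences to polynomial phases we use Leng's equidistribution theorem \cite{Le} and a commutator argument in the style of Furstenberg and Weiss \cite{FW}. Lemma \ref{lem:stash} is a version of the device that Manners \cite{Ma} calls stashing.

\subsection{Notation}
The letter $C$ denotes a large absolute constant, which may change from line to line. With the same convention we put
\[
\calQ(X)=\exp\big((\log X)^C\big),
\]
so that $\calQ(\calQ(X))=\calQ(X)$. A statement containing $C$ or $\calQ$ asserts that suitable constants exist. In a proof, the constants in the hypotheses are chosen last. The parameters $N,M,X,Y$ exceed a suitable absolute constant.

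We write $[K]=\ZZ\cap[1,K]$, and $\tau$ is the divisor function. For $\psi:\ZZ\to\mathbb C$, the norm $\|\psi\|_A$ is the total variation of the measure $\nu$ on $\TT$ with $\psi(z)=\int e(\alpha z)\,d\nu(\alpha)$. It is submultiplicative. A \emph{polynomial phase} is a function $e(P(n))$ with $P\in\RR[n]$ of degree at most $k$. Here $k\ge2$ is the absolute constant provided by Lemma \ref{lem:control}.

\section{Some properties of the forms $\Lambda_S$}\label{sec:2}

Let $N$ be a large real number and put
\[
I=\ZZ\cap[9N,12N],\qquad J=\ZZ\cap(10N,11N],\qquad \calR=\{(x,y)\in\ZZ^2:x\pm y\in I\}.
\]
Functions on these sets are extended by zero. For $f,g$ on $I$ we set
\[
\|f\|_p=\Big(\frac1N\sum_n|f(n)|^p\Big)^{1/p},\qquad
\|f\|_\calP=\sup_{\deg P\le k}\Big|\frac1N\sum_nf(n)e(P(n))\Big|,
\]
and $f\otimes g(x,y)=f(x+y)\overline{g(x-y)}$. For $\bff$ on $\calR$ let
\[
G_\bff(\xi)=\frac1N\sum_{y\ne0}\sum_x\bff(x,y)e(xy\xi).
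\]
Each solution of $xy=x'y'\ne0$ with $x,x'>0$ is uniquely of the form $(x,y,x',y')=(su,tv,tu,sv)$, where $s,t,u\ge1$, $(s,t)=1$ and $v\ne0$. Hence
\begin{equation}\label{eq:energy}
\|G_\bff\|_{L^2(\TT)}^2=\sum_S\Lambda_S(\bff,\bff),
\end{equation}
where the \emph{scale} $S$ runs over the powers of two in $[2,24N]$, and
\[
\Lambda_S(\bff,\bg)=\frac1{N^2}\sum_{\substack{S\le s+t<2S\\(s,t)=1}}\ \sum_{u\ge1}\sum_{v\ne0}\bff(su,tv)\overline{\bg(tu,sv)}.
\]
This form is Hermitian. We use three seminorms:
\[
\|\bff\|_S=\Lambda_S(|\bff|^2,1_\calR)^{1/2},\qquad
\|\bff\|_S^*=\sup_{|f|,|g|\le1}|\Lambda_S(\bff,f\otimes g)|,
\]
and $\|\bff\|_\otimes$, the least total mass with which $\bff$ is an integral of products $f\otimes g$ with $|f|,|g|\le1$. Then
\begin{equation}\label{eq:cs}
|\Lambda_S(\bff,\bg)|\le\|\bff\|_S\|\bg\|_S,\qquad |\Lambda_S(\bff,\bg)|\le\|\bff\|_S^*\|\bg\|_\otimes.
\end{equation}

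On products, $\Lambda_S$ becomes a quadrilinear form:
\[
\Lambda_S[f_1,f_2,f_3,f_4]=\Lambda_S(f_1\otimes\overline{f_2},\overline{f_3}\otimes f_4)=\frac1{N^2}\sum_{s,t,u,v}\prod_{i=1}^4f_i(L_i),
\]
where
\[
L_1=su+tv,\quad L_2=su-tv,\quad L_3=tu+sv,\quad L_4=tu-sv.
\]
With $(\epsilon_i)=(1,-1,-1,1)$ we have $\sum\epsilon_iL_i^2=0$. The terms that occur satisfy $s\asymp t\asymp S$, $u\asymp N/S$ and $|v|\ll N/S$, so there are $O(N^2)$ of them.

Put $S_*=\min(S,N/S)$. We call $(s,t)$ the \emph{short pair} if $S\le\sqrt N$; otherwise $(u,v)$ is the short pair. Exchanging the two pairs only changes the sign of $L_4$. If the short pair is fixed and has greatest common divisor $g$, then $L_i$ is a multiple of $g$ and takes each value $O(gN/S_*^2)$ times. So if the three functions other than $f_i$ are $1$-bounded, then $\Lambda_S[f_1,\dots,f_4]=N^{-1}\sum_nf_i(n)\calD(n)$, where the \emph{dual function} $\calD$ satisfies
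\begin{equation}\label{eq:dual}
|\calD(n)|\ll\sum_{g\mid n}\frac1g,\qquad\text{and}\qquad|\calD(n)|\ll1\quad\text{if }S\le\sqrt N.
\end{equation}
In particular $\|\calD\|_2\ll1$.

\begin{definition}
A scale $S$ is \emph{$M$-good} if $M\le S_*\le\sqrt N/M$.
\end{definition}

All but $O(\log M)$ scales are $M$-good.

\begin{definition}
A function on $\calR$ is \emph{$X$-local} if it equals $\phi_0(x,y)\phi_\infty(x/N,y/N)$ with the following properties. The function $\phi_0$ is $1$-bounded and has a period $q\le X$ in both variables. The function $\phi_\infty$ is the restriction of an $O(1)$-bounded $X$-Lipschitz function to one of the regions $\{x\pm y\in[9,12]\}$ and $\{x\pm y\in(10,11]\}$.
\end{definition}

\begin{definition}
A real polynomial is \emph{$X$-major} for the ranges $Y_1,\dots,Y_m$ if there is $q\in[X]$ such that the coefficient $\alpha$ of each nonconstant monomial $y_1^{j_1}\cdots y_m^{j_m}$ satisfies $\|q\alpha\|_{\RR/\ZZ}\le XY_1^{-j_1}\cdots Y_m^{-j_m}$. Unless stated otherwise, the range is $N$ for a polynomial in $n$, and the ranges are $S,S,N/S,N/S$ for a polynomial in $s,t,u,v$.
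\end{definition}

Two facts will be used repeatedly. The first is Weyl's theorem; see the abelian case of \cite[Theorem 8.6]{GT} and its erratum.

\smallskip\noindent\textbf{(W)} \emph{Let $B$ be a product of boundedly many progressions. Suppose that the $i$th has step at most $X$, lies in $[-CY_i,CY_i]$ and has at least $Y_i/X$ elements, where $Y_i\ge X^C$. If $P$ has bounded degree and $|\EE_Be(P)|\ge1/X$, then $P$ is $X^C$-major for the ranges $Y_i$.}

\smallskip\noindent\textbf{(L)} \emph{Let $S_*\ge X^C$, let $\phi,\phi'$ be $X$-local and let $\bff,\bg$ be $1$-bounded. Suppose that $|\Lambda_S(\phi\bff,\phi'\bg)|\ge1/X$. Then $|\EE_B\,\bff(su,tv)\overline{\bg(tu,sv)}|\ge X^{-C}$ for some product $B$ of four progressions with a common step $q\le X^C$. Moreover $|B|\ge N^2/X^C$, and $B$ lies in the range of summation except that $(s,t)=1$ is not required.}

\smallskip
To prove (L), write $1_{(s,t)=1}=\sum_{d\mid s,t}\mu(d)$, discard the terms with $d>CX$ and fix $d$ by pigeonholing. Then cut the range into small boxes and residue classes on which $\phi$ and $\phi'$ are nearly constant, and discard the boxes that meet a boundary.

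\begin{lemma}\label{lem:alg}
Let $P_1,\dots,P_4$ have degree at most $k$, and suppose that $\sum\epsilon_iP_i(L_i)$ is $X$-major. Then there is $\alpha$ such that each $P_i(n)-\alpha n^2$ is $X^C$-major. In particular, if one of the $P_i$ vanishes, then all of them are $X^C$-major.
\end{lemma}

\begin{proof}
Let $\alpha_i$ be the coefficient of $n^j$ in $P_i$. In $\sum\epsilon_iP_i(L_i)$, the monomials $(su)^j$ and $(tu)^j$ have coefficients $\alpha_1-\alpha_2$ and $\alpha_4-\alpha_3$. If $j\ne2$, then $(su)^{j-1}tv$ and $(tu)^{j-1}sv$ have coefficients $j(\alpha_1+\alpha_2)$ and $-j(\alpha_3+\alpha_4)$. If $j=2$, then $stuv$ has coefficient $2(\alpha_1+\alpha_2-\alpha_3-\alpha_4)$. All these monomials have size $N^j$. So we may take $\alpha$ to be the quadratic coefficient of $P_1$.
\end{proof}

Let $\ZZ_q=\prod_{p\mid q}\ZZ_p$ and $|x|_q=\prod_{p\mid q}|x|_p$. We define the integrals over hyperbolas
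\[
\Pi\phi_\infty(z)=\int_0^\infty\phi_\infty(x,z/x)\frac{dx}x,\qquad
\Pi_q\phi_0(z)=\int_{x,\,z/x\in\ZZ_q}\phi_0(x,z/x)\frac{dx}{|x|_q}.
\]

\begin{lemma}\label{lem:asym}
Let $\phi,\phi'$ be $X$-local and let $q$ be a common period of $\phi_0,\phi_0'$. Then
\[
\Lambda_S(\phi,\phi')=c_q\log2\int_\RR\Pi\phi_\infty\,\overline{\Pi\phi'_\infty}\,dz\int_{\ZZ_q}\Pi_q\phi_0\,\overline{\Pi_q\phi_0'}\,dz+O(X^CS_*^{-1/C}),
\]
where $c_q=\prod_{p\mid q}(1-p^{-1})\prod_{p\nmid q}(1-p^{-2})$. The main term does not depend on $S$.
\end{lemma}

\begin{proof}
M\"obius inversion and Riemann sums give the error term. The main term is the product of the real integral and of the $p$-adic integrals over $\max(|s|_p,|t|_p)=1$. Over each of these fields, the substitution $x=su$, $x'=tu$, $z=stuv$ gives
\[
ds\,dt\,du\,dv=\frac{ds}{|s|}\frac{dx}{|x|}\frac{dx'}{|x'|}\,dz.
\]
Fix $x$ and $x'$. The condition $S\le s+t<2S$ restricts $s$ to a set with $\int ds/s=\log2$. The condition $\max(|s|_p,|t|_p)=1$ restricts $s$ to a set with $\int ds/|s|_p=1-1/p$. Under the latter condition, $u,v\in\ZZ_p$ if and only if $x,x',z/x,z/x'\in\ZZ_p$.
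\end{proof}

An \emph{atom} is a function $e(P)\otimes e(P')$ on $\calR$, where both factors are polynomial phases. A \emph{$J$-atom} is an atom multiplied by the local function $1_J\otimes1_J$. Combining (L), (W) and Lemma \ref{lem:alg} gives the following.

\begin{lemma}\label{lem:atoms}
Let $\phi,\phi'$ be $X$-local and let $\ba,\ba'$ be atoms. Suppose that $S_*\ge X^C$ and $|\Lambda_S(\phi\ba,\phi'\ba')|\ge1/X$. Then for some $\alpha$, each of the four polynomials defining $\ba$ and $\ba'$ differs from $\alpha n^2$ by an $X^C$-major polynomial. In particular $\ba\,e(-4\alpha xy)$ and $\ba'e(-4\alpha xy)$ are $X^C$-local.
\end{lemma}

Multiplying both arguments by $e(4\alpha xy)$ does not change $\Lambda_S$. So in the situation of Lemma \ref{lem:atoms}, the form can be evaluated by Lemma \ref{lem:asym}.

\section{An inverse theorem for the forms $\Lambda_S$}\label{sec:3}

We are going to prove the following.

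\begin{proposition}\label{prop:inv}
Let $f_1,\dots,f_4$ be $1$-bounded and let $S$ be $\calQ(X)$-good. If $|\Lambda_S[f_1,\dots,f_4]|\ge1/X$, then $\|f_i\|_\calP\ge1/\calQ(X)$ for each $i$.
\end{proposition}

To treat unbounded coefficients we also need the \emph{exceptional case}
\[
f_3=f_4=1_I,\qquad N^{1/3}\le S\le N^{2/3},\qquad X\ge\log N,\qquad\calQ(X)\le N^{1/3}.
\]
In this case the proposition holds for $i=1,2$ without the assumption that $S$ is good. We prove both statements together. In the exceptional case $f_3$ and $f_4$ are never altered.

\subsection{Control by a Gowers norm}
For finite multisets $H_1,\dots,H_d\subset\ZZ$, consider the nonnegative quantity
\[
\square(f;H_1,\dots,H_d)=\frac1N\sum_n\EE_{h_j^0,h_j^1\in H_j}\prod_{\omega\in\{0,1\}^d}\mathcal C^{|\omega|}f\big(n+h_1^{\omega_1}+\dots+h_d^{\omega_d}\big),
\]
where $\mathcal C$ denotes complex conjugation. The norm $\|f\|_{U^{k+1}}$ is the normalized Gowers norm on $I$.

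We use the concatenation theorem \cite[Corollary 6.2]{KKL} (see also \cite[Section 5]{GS}) in the following form. Let $\ell$ be a power of two, let $f$ be $1$-bounded on $I$, and let $y$ range over a finite set. Suppose that $\EE_y\square(f;H_{1,y},\dots,H_{d,y})\ge1/X$. Then for some $m=O_{d,\ell}(1)$,
\begin{equation}\label{eq:kkl}
\EE_{y_1,\dots,y_m}\square\big(f;(H_{j,y_{i_1}}+\dots+H_{j,y_{i_\ell}})_{j\le d,\ i_1<\dots<i_\ell\le m}\big)\ge X^{-O_{d,\ell}(1)}.
\end{equation}

\begin{lemma}\label{lem:concat}
Let $Q_1,\dots,Q_d$ be nonzero integer polynomials in $y\in\prod_i[-Y_i,Y_i]$ with coefficients of size at most $X$. Assume that $d$, the degrees and the number of variables are bounded. Let $Y_i\ge X^2$ and $K\ge N^{1/5}$, and suppose that each monomial that occurs is at least $N/(XK)$ at the point $(Y_i)$. If $f$ is $1$-bounded on $I$ and
\[
\EE_y\square\big(f;Q_1(y)[K],\dots,Q_d(y)[K]\big)\ge1/X,
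\]
then $\|f\|_{U^{k+1}}\ge X^{-C}$ for some $k=O(1)$.
\end{lemma}

\begin{proof}
We may discard the points $y$ at which some $Q_j$ vanishes. Averaging over the remaining points, put
\[
\Theta_j(\xi)=\EE_y\big|\EE_{z\in[K]}e(\xi Q_j(y)z)\big|^2.
\]
Suppose that $\Theta_j(\xi)\ge\eta\ge N^{-1/C}$. Freeze the variables with $Y_i\le(2/\eta)^C$, in such a way that $Q_j$ remains nonzero and the average over the other variables is $\gg\eta$. Now apply (W) to $\xi Q_j(y)(z-z')$. We obtain $\|b\xi\|_{\RR/\ZZ}\le(X/\eta)^C/N$ for some positive integer $b\le(X/\eta)^C$. Hence $\{\Theta_j\ge\eta\}$ has measure at most $(X/\eta)^C/N$. It follows that $\int_\TT\Theta_j^\ell\le X^C/N$ for some power of two $\ell=O(1)$.

Apply \eqref{eq:kkl} with this $\ell$. If $\sigma$ is the uniform probability measure on one of the multisets there, then $\EE\|\sigma\|_{\ell^2}^2=\int\Theta_j^\ell$ for the corresponding $j$. By Markov's inequality there are $y_1,\dots,y_m$ for which the box average is at least $X^{-C}$ and all these measures satisfy $\|\sigma\|_{\ell^2}^2\le X^C/N$. The law of the difference $h^1-h^0$ obeys the same bound. The Cauchy--Schwarz inequality in these differences now gives $\|f\|_{U^{k+1}}\ge X^{-C}$, where $k$ is the number of multisets.
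\end{proof}

\begin{lemma}\label{lem:control}
There is an absolute constant $k$ such that, under the hypotheses of Proposition \ref{prop:inv}, we have $\|f_i\|_{U^{k+1}}\ge X^{-C}$.
\end{lemma}

\begin{proof}
We take $i=1$, since the other cases differ only in notation. By (L) we have $|\EE_B\prod f_j(L_j)|\ge X^{-C}$, where $B$ has step $q\le X^C$.

We shall use the following standard consequence of the Cauchy--Schwarz inequality. Let $f$ and the $g_j$ be $1$-bounded and supported on intervals of length $O(N)$, and let $K'\ge X^C$. Then
\begin{equation}\label{eq:linear}
\Big|\sum_n\EE_{z\in[K']}f(n)\prod_jg_j(n+Q_jz)\Big|\ge\frac NX
\quad\Longrightarrow\quad\square\big(f;(Q_j[K])_j\big)\ge X^{-C},
\end{equation}
where $K=K'/X^C$. To see this, translate $n$ by $\sum Q_jh_j$ and $z$ by $-\sum h_j$, with $h_j\in[K]$. The $j$th factor then does not depend on $h_j$.

Consider first a good scale. After exchanging the pairs if necessary, $(s,t)$ is the short pair. We may discard the pairs with $\gcd(s,t)>X^C$. As functions of $(u,v)$, the forms $L_2,L_3,L_4$ are invariant under the vectors $(t,s)$, $(s,-t)$, $(s,t)$ respectively. These vectors change $L_1$ by $2st$, $s^2-t^2$ and $s^2+t^2$. Translate $(u,v)$ by $q$ times multiples of them of size at most $H=N/(X^CS_*^2)$, and apply the Cauchy--Schwarz inequality three times. For fixed $(s,t)$, the form $L_1$ takes each value at most $X^CN/S_*^2$ times. By positivity we obtain
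\begin{equation}\label{eq:box}
\EE_{|s|,|t|\le CS_*}\square\big(f_1;2qst[H],q(s^2-t^2)[H],q(s^2+t^2)[H]\big)\ge X^{-C}.
\end{equation}
If $S_*\le N^{1/4}$, then Lemma \ref{lem:concat} applies with $K=H$.

Now let $S_*>N^{1/4}$. Expand \eqref{eq:box}, write $m_j=h_j^1-h_j^0$, and translate $(s,t)$ by $(2z,z)$ with $z\in[S_*/X^C]$. On average over $m\in[-H,H]^3$ and $(s,t)$, we get
\[
\Big|\sum_n\EE_zf_1(n)\prod_{\omega\in\{0,1\}^3\setminus\{0\}}g_\omega(n+A_\omega z^2+B_\omega z)\Big|\ge\frac N{X^C}.
\]
Here the $g_\omega$ are translates of $f_1$ or $\overline{f_1}$, and
\[
A_\omega=q(4\omega_1m_1+3\omega_2m_2+5\omega_3m_3).
\]
We sort the factors into classes according to $\omega$, with $f_1(n)$ in the class $0$.

Consider the following step. Choose a factor in a class $\omega\ne0$, and translate $n$ so that its argument becomes $n$. Remove this factor by the Cauchy--Schwarz inequality, and apply van der Corput's inequality in $z$ with a new shift $|k_l|\le S_*/X^C$. The other factors of class $\omega$ now have arguments linear in $z$, so each of them merges with its shifted copy. Each factor of a class $\omega'\ne\omega$ acquires a copy whose linear coefficient is increased by $2(A_{\omega'}-A_\omega)k_l$. Thus the class $\omega$ loses one member.

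We empty the nonzero classes one after another. This takes $l_0=O(1)$ steps, in classes $\omega^{(1)},\dots,\omega^{(l_0)}$, say. Only the class $0$ remains. After a last translation of $n$ we are in the situation of \eqref{eq:linear} on average, with $f=f_1$ and
\[
Q_e=-2\sum_{l\le l_0}e_lA_{\omega^{(l)}}k_l,\qquad e\in\{0,1\}^{l_0}\setminus\{0\}.
\]
These are nonzero bilinear forms in $m$ and $(k_l)$. So Lemma \ref{lem:concat} applies with $K=S_*/X^C$. It is here that we need $H$ to exceed a large power of $X$.

In the exceptional case we have $|\EE_Bf_1(su+tv)f_2(su-tv)|\ge X^{-C}$. Since $\sum_{y\le CN}\tau(y)^2\ll N\log^3N\le NX^3$, the Cauchy--Schwarz inequality gives
\[
\sum_{|y|\le CN}\big|\EE_{s,u}f_1(su+y)f_2(su-y)\big|\ge N/X^C.
\]
Remove the absolute value by a unimodular function of $y$, and apply \eqref{eq:linear} in the variable $u$. The directions are $qs$ and $2qs$, and Lemma \ref{lem:concat} applies with $K=N/(SX^C)$.
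\end{proof}

\subsection{From nilsequences to polynomial phases}

\begin{lemma}\label{lem:stash}
Let $\calL(f)=N^{-1}\sum_{n\in I}f(n)\calD(n)$, where $|\calD(n)|\le X\sum_{g\mid n}1/g$. Let $\mathcal F$ be a family of $1$-bounded functions that is closed under conjugation. Suppose that every $1$-bounded $f$ with $|\calL(f)|\ge X^{-5}$ satisfies $|\sum_nf(n)\theta(n)|\ge N/\calQ(X)$ for some $\theta\in\mathcal F$. If $|\calL(f)|\ge1/X$ for some $1$-bounded $f$, then $|\calL(\theta)|\ge1/\calQ(X)$ for some $\theta\in\mathcal F$.
\end{lemma}

\begin{proof}
By separating the divisors $g>e^X$ we find $\calD'$ with $|\calD'|\le2X^2$ and $\|\calD-\calD'\|_1\ll Xe^{-X}$. Then $\|\calD'\|_2\gg1/X$, so $f=\overline{\calD'}/(2X^2)$ satisfies $|\calL(f)|\gg X^{-4}$. Hence $\calD'$ has correlation at least $1/\calQ(X)$ with a member of $\mathcal F$. The same is then true of $\calD$.
\end{proof}

We follow the terminology of \cite{Le}. A nilsequence $F(g(n)\Gamma)$ has \emph{size} $X$ if $|F|\le1$, the dimension of $G$ is at most $\log X$, and both the complexity of $G/\Gamma$ and the Lipschitz norm of $F$ are at most $X$. Nilsequences in one variable will have degree at most $k$. Let $G_{(j)}$ denote the lower central series. The nilsequence is \emph{$j$-vertical} if $G$ has step at most $j$ and $F(hx)=e(\zeta(h))F(x)$ for all $h\in G_{(j)}$, with a frequency $\zeta$ of size at most $X$. A $1$-vertical nilsequence is a multiple of a polynomial phase. We quote four results.

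\begin{itemize}
\item[(N1)] \cite[Theorem 1.2]{LSS}. If $|f|\le1$ and $\|f\|_{U^{k+1}}\ge1/X$, then $f$ has correlation at least $1/\calQ(X)$ with a nilsequence of size $\calQ(X)$.
\item[(N2)] \cite[Lemma A.6]{Le}. A nilsequence of size $X$ and step at most $j$ is uniformly within $X^{-2}$ of a combination of $j$-vertical nilsequences of size $\calQ(X)$. The coefficients have absolute sum at most $\calQ(X)$.
\item[(N3)] \cite[Theorem 4]{Le}. Consider a $j$-vertical nilsequence of size $X$ and bounded degree in four variables, with $\zeta\ne0$. Suppose that its average over $[N_1]\times\dots\times[N_4]$ is at least $1/X$ in modulus, where all $N_i\ge\calQ(X)$. Then there are at most $\dim G$ horizontal characters $\eta$ of size at most $\calQ(X)$ with the following properties. Each $\eta\circ g$ is $\calQ(X)$-major for the ranges $N_i$, and $\zeta([w_1,\dots,w_j])=0$ for all $w_1,\dots,w_j$ in their common kernel.
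\item[(N4)] \cite[Lemma A.1]{Le}. Let $F(g(n)\Gamma)$ have size $X$ and be normalized so that $g(0)$ is the identity. Suppose we are given horizontal characters $\eta$ of size at most $X$ for which $\eta\circ g$ is $X$-major. Then $g=\varepsilon g'\gamma$, where $\varepsilon$ is $(\calQ(X),N)$-smooth, $\gamma$ is $\calQ(X)$-rational, and $g'$ takes values in the common kernel of these characters.
\end{itemize}

\begin{lemma}\label{lem:step}
Let $j\ge2$ and $S_*\ge\calQ(X)$. Let $\theta_1,\dots,\theta_4$ be $j$-vertical nilsequences of size $X$ with $|\Lambda_S[\theta_1,\dots,\theta_4]|\ge1/X$. Then for each $i$ the set $I$ splits into at most $\calQ(X)$ progressions, on each of which $\theta_i$ is within $X^{-2}$ of a nilsequence of size $\calQ(X)$ and step at most $j-1$.
\end{lemma}

\begin{proof}
Write $\theta_i=F_i(g_i(n)\Gamma_i)$, with group $G_i$ and frequency $\zeta_i$, and take $i=1$. If $\zeta_1=0$, then $\theta_1$ descends to $G_1/(G_1)_{(j)}$ and we are done. Otherwise apply (L). Then apply (N3) to the sequence $(g_i(L_i))_{i\le4}$ in $G_1\times\dots\times G_4$, which has degree at most $2k$, and to the frequency $\sum\zeta_i$. Let $\calH$ be the span of the resulting characters $\eta=(\eta_1,\dots,\eta_4)$, and let $U$ be their common kernel.

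For $m=2,3$ put $\calH_m=\{\eta\in\calH:\eta_m=0\}$. By Cramer's rule, $\calH_m$ has a basis consisting of integer combinations of the given characters, with coefficients of size at most $\calQ(X)$. For $\eta$ in this basis the polynomial $\sum_i\eta_i(g_i(L_i))$ is $\calQ(X)$-major, and one of its four summands vanishes. By Lemma \ref{lem:alg}, the polynomial $\eta_1\circ g_1$ is $\calQ(X)$-major. Let $G'\le G_1$ be the common kernel of all the characters $\eta_1$ obtained from $\calH_2$ and $\calH_3$.

By duality in the abelianization, each $w\in G'$ is the first component of an element $(w,*,1,1)\in U$, and also of an element $(w,1,*,1)\in U$. Given $w_1,\dots,w_j\in G'$, lift $w_2$ in the second way and all the others in the first way. The commutator of the lifts is $([w_1,\dots,w_j],1,1,1)$. Therefore $\zeta_1$ vanishes on $G'_{(j)}$.

By (N4) we have $g_1=\varepsilon g'\gamma$ with $g'$ taking values in $G'$. Split $I$ into $\calQ(X)$ progressions on each of which $\gamma(n)\Gamma_1$ equals a constant $\gamma_0\Gamma_1$ and $\varepsilon(n)$ is close to a constant $\varepsilon_0$. On such a progression, $\theta_1(n)$ is within $X^{-2}$ of
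\[
F_1\big(\varepsilon_0\gamma_0\cdot\gamma_0^{-1}g'(n)\gamma_0\Gamma_1\big).
\]
The subgroup $G'$ is normal and $\calQ(X)$-rational, so this is a nilsequence on $G'$ of size $\calQ(X)$; see \cite[Appendix B]{Le} for the bounds. It descends to $G'/G'_{(j)}$.
\end{proof}

\begin{lemma}\label{lem:replace}
Under the hypotheses of Proposition \ref{prop:inv}, the function $f_i$ can be replaced by a polynomial phase so that $|\Lambda_S|\ge1/\calQ(X)$. The other three functions are left unchanged.
\end{lemma}

\begin{proof}
We prove this with a $j$-vertical nilsequence of size $\calQ(X)$ in place of the phase, by downward induction on $j$. For $j=k$ it follows from Lemma \ref{lem:control}, (N1), Lemma \ref{lem:stash} and (N2).

Assume the claim for some $j\ge2$, and replace $f_i$ by a $j$-vertical $\theta_i$. Replace the other functions in the same way for a moment. Lemma \ref{lem:step} then gives a description of $\theta_i$. Now restore the other functions and use this description. We find that $\theta_i$ can be replaced by $1_P\theta$, where $P$ is a progression and $\theta$ has step at most $j-1$.

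For any $\kappa\in(0,1/2)$, the function $1_P$ is within $\kappa$ in $\|\cdot\|_2$ of a function with $A$-norm at most $\kappa^{-C}$. Since $\|\calD\|_2\ll1$, we can replace $1_P$ by a linear phase, which we absorb into $\theta$. Finally we apply (N2).
\end{proof}

\begin{lemma}\label{lem:three}
Let $S$ be as in Proposition \ref{prop:inv}, and suppose that $|\Lambda_S[f_1,\dots,f_4]|\ge1/X$, where the three functions other than $f_i$ are polynomial phases. Assume either that $|f_i|\le1$, or that $\|f_i\|_2\le2$ and $S\le\sqrt N$. Then $\|f_i\|_\calP\ge1/\calQ(X)$.
\end{lemma}

\begin{proof}
Take $i=1$. In the second case the dual function is bounded and has $L^2$ norm $\gg1/X$. So in both cases some $1$-bounded function in the first place gives $|\Lambda_S|\gg X^{-2}$. By Lemmas \ref{lem:replace} and \ref{lem:atoms} there is $\alpha$ such that $f_j(n)=e(\epsilon_j\alpha n^2+P_j(n))$ for $j=2,3,4$, where the $P_j$ are $Y$-major and $Y=\calQ(X)$. Put $g(n)=f_1(n)e(-\alpha n^2)$. Since $\sum\epsilon_jL_j^2=0$, our sum is the sum of $g(L_1)$ against local weights.

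We claim that the following holds for at least $S_*^2/Y^C$ short pairs with greatest common divisor at most $Y^C$. The average of $g(L_1)$ is at least $Y^{-C}$ in modulus when the other pair runs over a suitable product of two progressions, of step $q\le Y^C$ and relative density at least $Y^{-C}$. In the first case this follows from (L). In the second case we localize in $(u,v)$ only, for each coprime $(s,t)$. By the Cauchy--Schwarz inequality, discarding a proportion $\kappa$ of the points $(u,v)$ costs $O(\sqrt\kappa)$, so the same argument applies.

Call the short pair $(s,t)$, and translate $u$ by $qh$ with $h\in[H]$, where $H=N/(S_*Y^C)$. By the Cauchy--Schwarz inequality,
\[
\EE_{|s|\le CS_*}\sum_n\big|\EE_{h\in[H]}g(n+qsh)\big|^2\ge N/Y^C.
\]
The left-hand side equals $\int_\TT|\hat g|^2\Theta$, where $\Theta(\xi)=\EE_s|\EE_he(\xi qsh)|^2$. We have $\int|\hat g|^2\ll N$. By (W), the set where $\Theta\ge Y^{-C}$ has measure at most $Y^C/N$. Hence $\sup|\hat g|\ge N/Y^C$.
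\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inv}]
Use Lemma \ref{lem:replace} to replace the functions other than $f_i$ by polynomial phases, and apply Lemma \ref{lem:three}.
\end{proof}

\subsection{Consequences}

\begin{lemma}\label{lem:const}
Let $S$ and $S'$ be $\calQ(X)$-good.

\textup{(i)} If $\|\bff\|_\otimes\le X$ and $\|\bff\|_S^*\ge1/X$, then $|\Lambda_S(\bff,\ba)|\ge1/\calQ(X)$ for some atom $\ba$.

\textup{(ii)} If $f_1,\dots,f_4$ are $1$-bounded, then $|\Lambda_S[f_1,\dots,f_4]-\Lambda_{S'}[f_1,\dots,f_4]|\le1/X$. This also holds if $S$ and the $f_i$ are as in the exceptional case.
\end{lemma}

\begin{proof}
View either expression as a functional of one of the functions. If it is large, then one of the forms $\Lambda_S[\cdots]$ or $\Lambda_{S'}[\cdots]$ of which it is composed is large. By Proposition \ref{prop:inv}, Lemma \ref{lem:stash} therefore applies to the family of polynomial phases. Two applications give (i).

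If (ii) fails, then in the same way the difference is at least $1/\calQ(X)$ for four polynomial phases. This contradicts Lemmas \ref{lem:atoms} and \ref{lem:asym}.
\end{proof}

The next lemma allows two of the four functions to be merely square integrable.

\begin{lemma}\label{lem:L2}
For each $X$ there is $Y$ with $X\le Y\le\calQ(X)$ and the following property. Let $h,g$ satisfy
\[
\|h\|_2,\|g\|_2\le2,\qquad\|h\|_\infty,\|g\|_\infty\le Y^2,\qquad\|h\|_\calP\le1/Y.
\]
Suppose that two of $f_1,\dots,f_4$ are $h$ and $g$, and that the other two are $1$-bounded. Then $|\Lambda_S[f_1,\dots,f_4]|\le1/X$ for every $\calQ(Y)$-good $S$.
\end{lemma}

\begin{proof}
Let $Y=\exp((\log X)^{C_1})$, with $C_1$ to be chosen. By Lemma \ref{lem:const}(ii) it suffices to prove the bound $1/(2X)$ for one scale with $Y\le S\le\min(\calQ(Y),N^{1/10})$.

For $i\ne j$, let $R(n,m)$ be the number of terms with $L_j=n$ and $L_i=m$. If $n$ and the coprime pair $(s,t)$ are given, then $m$ determines $(u,v)$. Moreover $m$ lies in a single class modulo $d$, where $d\ll S^2$ is one of $2st$, $|s^2-t^2|$, $s^2+t^2$. Each $d$ arises from $O(\tau(d))$ pairs. Hence, uniformly in $n$,
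\[
\sum_mR(n,m)^2\ll\sum_{d,d'\ll S^2}\tau(d)\tau(d')\Big(\frac N{[d,d']}+1\Big)\ll N(\log S)^C.
\]
Since $X$ is large, this gives $\sum_mR(n,m)|h(m)|\le NX$. So if one place holds $h$ and two places hold $1$-bounded functions, then the dual function of the fourth place is bounded by $X$.

Suppose that the desired bound fails. The part of $g$ with $|g|>X^3$ has $L^1$ norm at most $4X^{-3}$, so it contributes $O(X^{-2})$. After rescaling we may thus assume that all functions other than $h$ are $1$-bounded and that $|\Lambda_S|\ge X^{-5}$.

We now replace these three functions by polynomial phases, one at a time, using Lemma \ref{lem:stash}. To check its hypothesis, suppose that $|\Lambda_S|\ge\delta$ with $h$ and three $1$-bounded functions. The dual function of the place of $h$ is bounded by \eqref{eq:dual} and has $L^2$ norm $\gg\delta$. So $h$ can be exchanged for a $1$-bounded function with $|\Lambda_S|\gg\delta^2$, and Proposition \ref{prop:inv} applies.

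Lemma \ref{lem:three} finally gives $\|h\|_\calP\ge1/\calQ(X)$, with a constant that does not depend on $C_1$. This is a contradiction if $C_1$ is large.
\end{proof}

\section{Approximation by functions of the product}\label{sec:4}

Fix a smooth function $W\ge0$ supported in $[10,11]$ with $\int W(x)\,dx/x=1$. For $\psi:\ZZ\to\mathbb C$ supported in $|z|\le10N^2$, put
\[
\psi^\circ(x,y)=W(x/N)\psi(xy).
\]
This function is supported in $\calR$. Fourier inversion for $W$ and the identity $4xy=(x+y)^2-(x-y)^2$ show that $\|\psi^\circ\|_\otimes\ll\|\psi\|_A$.

\begin{proposition}\label{prop:approx}
Let $|a|\le1_J$. For each $X$ there are $M$ with $X\le M\le\calQ(X)$ and a function $\psi$, supported in $|z|\le10N^2$ and with $\|\psi\|_A\le M$, such that $\br=a\otimes a-\psi^\circ$ satisfies
\[
\|\br\|_S^*\le1/X,\qquad|\Lambda_S(\br,\br)|\le1/X
\]
for every $M$-good $S$.
\end{proposition}

We first treat a single atom. It is important that $\psi$ does not depend on $Y$ in the next statement.

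\begin{lemma}\label{lem:radial}
Let $\ba=e(4\alpha xy)\phi$ be a $J$-atom, where $\phi$ is $X$-local. Then there is $\psi$, supported in $|z|\le10N^2$ and with $\|\psi\|_A\le X^C$, such that $\|\ba-\psi^\circ\|_S^*\le1/Y$ whenever $Y\ge X$ and $S$ is $\calQ(Y)$-good.
\end{lemma}

\begin{proof}
Let $q$ be the period of $\phi_0$. We define
\[
\psi(z)=e(4\alpha z)\psi_0(z)\psi_\infty(z/N^2),\qquad\psi_0=\frac{\Pi_q\phi_0}{\Pi_q1},\qquad\psi_\infty=\Pi\phi_\infty.
\]
Then $|\psi_0|\le1$, and
\begin{equation}\label{eq:match}
\Pi\big(W(x)\psi_\infty(xy)\big)=\Pi\phi_\infty,\qquad\Pi_{q'}\big(\psi_0(xy)\big)=\Pi_{q'}\phi_0\quad\text{whenever }q\mid q'.
\end{equation}
The hyperbolas $xy=z$ cross the boundary of $\{x\pm y\in(10,11]\}$ transversally. So $\psi_\infty$ is $O(X)$-Lipschitz, and it is supported in $[-6,6]$. Hence $\psi_\infty(z/N^2)$ has $A$-norm $O(X)$.

Next we bound $\|\psi_0\|_A$. The function $\phi_0$ is a combination of $q^2$ products, over $p^b\,\|\,q$, of indicators of classes modulo $p^b$. Consider one such indicator, and let $p^\nu\,\|\,z$. Its contribution to $\psi_0(z)$ is an average over the $\nu+1$ possible valuations of $x$. If $\nu<2b$, this average depends only on $z$ modulo $p^{3b}$. If $\nu\ge2b$, it equals $c_1+c_2/(\nu+1)$, with constants $|c_1|\le1$ and $|c_2|\le4b$. We define the value at $z=0$ as the limit. Since $\|1_{p^\nu\mid z}\|_A=1$, summation by parts in $\nu$ shows that the $A$-norm of this factor is at most $p^{4b}$. Thus $\|\psi_0\|_A\le q^6$.

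By Lemma \ref{lem:const}(i), it remains to show that $|\Lambda_S(\ba-\psi^\circ,\ba')|<1/Y'$ for every atom $\ba'$, where $Y'=\calQ(Y)$. Let $m=\lceil C\log Y'\rceil$, and let $\psi_0'$ be the restriction of $\psi_0$ to those $z$ with $p^m\nmid z$ for all $p\mid q$. The function $\psi_0(z)$ does not change when $z$ is multiplied by a unit congruent to $1$ modulo $q$. So $\psi_0'$ has period $q^{m+1}\le\calQ(Y)$. The proportion of $(s,t,u,v)$ with $p^m\mid stuv$ for some $p$ is $O(2^{-m/4})$, both in $\Lambda_S$ and in the $p$-adic integrals. So we may replace $\psi_0$ by $\psi_0'$.

After this change, both $\ba$ and $\psi^\circ$ are $e(4\alpha xy)$ times a $\calQ(Y)$-local function. By Lemma \ref{lem:atoms} there are two possibilities. Either $\Lambda_S(\ba,\ba')$ and $\Lambda_S(\psi^\circ,\ba')$ are both at most $1/(10Y')$ in modulus, or $\ba'e(-4\alpha xy)$ is $\calQ(Y)$-local. In the second case Lemma \ref{lem:asym} applies to both forms. By \eqref{eq:match}, the two main terms agree up to $O(2^{-m/4})$.
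\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Let $Y_1$ be the number given by Lemma \ref{lem:L2} for $X^2$, and let $Y_2$ be the number given by it for $Y_1^5$. For $i=1,2$ we run the following greedy procedure, starting from $a$. As long as the current function has $\calP$-norm larger than $1/Y_i$, subtract its orthogonal projection onto a function $1_Je(P)$ that witnesses this. The squared moduli of the coefficients have sum at most $1$. We end with $a=a_i+h_i$, where $a_i$ is a combination of functions $1_Je(P)$ whose coefficients have absolute sum at most $2Y_i$, and
\[
\|h_i\|_2\le2,\qquad\|h_i\|_\infty\le Y_i^2,\qquad\|h_i\|_\calP\le1/Y_i.
\]
Then $a\otimes a=a_1\otimes a_2+\be$, where $\be=h_1\otimes a+a_1\otimes h_2$. For $\calQ(Y_2)$-good $S$, Lemma \ref{lem:L2} gives
\begin{align*}
\|h_1\otimes a\|_S^*&\le X^{-2},&|\Lambda_S(h_1\otimes a,h_1\otimes a)|&\le X^{-2},\\
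\|a_1\otimes h_2\|_S^*&\le2Y_1^{-4},&|\Lambda_S(a_1\otimes h_2,a_1\otimes h_2)|&\le4Y_1^{-3}.
\end{align*}
Since $\|h_1\otimes a\|_\otimes\le Y_1^2$, it follows that $\|\be\|_S^*+|\Lambda_S(\be,\be)|\ll X^{-2}$.

Put $Z=Y_2^3$, so that $\|\be\|_\otimes\le Z$. Write $a_1\otimes a_2=\sum\lambda_j\ba_j$, where the $\ba_j$ are $J$-atoms and $\sum|\lambda_j|\le Z$. Let $\be'$ be the part of this sum in which $\|\ba_j\|_S^*\le Z^{-3}$ for all $\calQ(Z)$-good $S$. Then $\|\be'\|_S^*\le Z^{-2}$ and $\|\be'\|_\otimes\le Z$.

By Lemmas \ref{lem:const}(i) and \ref{lem:atoms}, each remaining $\ba_j$ is $e(4\alpha_jxy)$ times a $\calQ(Z)$-local function. Let $\psi_j$ be given by Lemma \ref{lem:radial}. Summing over the remaining $j$, put
\[
\psi=\sum\lambda_j\psi_j,\qquad\be''=\sum\lambda_j(\ba_j-\psi_j^\circ).
\]
Then $\|\psi\|_A+\|\be''\|_\otimes\le Z'$ for some $Z'$ with $Z\le Z'\le\calQ(Z)$. Taking $Y=(Z')^3$ in Lemma \ref{lem:radial} gives $\|\be''\|_S^*\le(Z')^{-2}$ for all $\calQ(Z')$-good $S$.

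We have $\br=\be+\be'+\be''$. Both assertions now follow from the second inequality in \eqref{eq:cs}, with $M=\calQ(Z')$.
\end{proof}

\section{Estimates for functions of the product}\label{sec:5}

\begin{proposition}\label{prop:weak}
Let $\psi$ be supported in $|z|\le10N^2$, with $\|\psi\|_A\le M\le N^{1/C}$. Suppose that $\Lambda_S(\psi^\circ,\psi^\circ)\le\beta^2$ for every $M$-good $S$, where $\beta\ge1/M$. Then
\[
\sup_S\|\psi^\circ\|_S+\|G_{\psi^\circ}\|_{L^{2,\infty}(\TT)}\ll\beta(\log M)^C,
\]
where the supremum is over all scales.
\end{proposition}

Throughout this section $\Phi=|\psi|^2$, and $\chi$ is a fixed smooth compactly supported function equal to $1$ on $[-10,10]$. Both $\psi$ and $\Phi$ are integrals of the functions $\chi(z/N^2)e(\alpha z)$, with total masses at most $M$ and $M^2$ respectively.

\begin{lemma}\label{lem:dom}
For $D\le N$ and any $S$, put $\calE(D,S)=N^{-2}\sum\Phi(stuv)$. The sum is over $(s,t)=1$, $S\le s+t<2S$, $5D\le su,tu\le12D$ and $v\ne0$. Then $\calE(D,S)\ll\beta^2(\log M)^C$.
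\end{lemma}

\begin{proof}
For $m\ge1$ let $\Phi[m]=mN^{-2}\sum_{v\in\ZZ}\Phi(mv)\ge0$. By orthogonality,
\[
\Phi[m]=\sum_{q\mid m}\gamma(q),\qquad\gamma(q)=\frac1{N^2}\sum_{\substack{b\bmod q\\(b,q)=1}}\sum_z\Phi(z)e(bz/q).
\]
Fractions with denominator at most $R$ are $R^{-2}$-separated, so
\begin{equation}\label{eq:gamma}
\sum_{q\le R}|\gamma(q)|\ll M^2(1+R^2/N^2).
\end{equation}
For $X_1,X_2,X_3\ge1$ with $X_1X_2X_3\ll N^{3/2}$, consider
\[
T(X_1,X_2,X_3)=\sum_{\substack{X_i\le x_i<2X_i\\(x_1,x_2)=1}}\frac{\Phi[x_1x_2x_3]}{x_1x_2x_3}.
\]
We claim that
\begin{equation}\label{eq:T}
T(X_1,X_2,X_3)\ll\beta^2(\log M)^3.
\end{equation}

Put $Q=M^{20}$. The terms with $q\mid x_1x_2x_3$ have total weight $\ll\tau(q)^2/q$. So by \eqref{eq:gamma}, the moduli $q>Q$ contribute $O(M^2Q^{-1/4})=O(M^{-3})$ to $T$. Detect the condition $(x_1,x_2)=1$ by M\"obius inversion and discard the divisors larger than $Q$, with a smaller error. What remains is a combination of bounded functions of period at most $Q^2$, whose coefficients have absolute sum $O(M^2Q)$. This has two consequences.

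First, $T$ changes by $O(M^{-3})$ if some $X_i\ge Q^4$ is replaced by $Q^4$. Second, there is a number $T_\infty$ such that $T=(\log2)^3T_\infty+O(M^{-3})$ whenever all $X_i\ge Q^4$. For the good scale $S\in[Q^4,2Q^4)$, the same computation with $(x_1,x_2,x_3)=(s,t,u)$ and the weight $W(su/N)W(tu/N)$ gives
\[
\Lambda_S(\psi^\circ,\psi^\circ)=(\log2)T_\infty+O(M^{-3}).
\]
So $T\ll\beta^2$ whenever all $X_i\ge Q^4$.

By the first consequence, it suffices to prove \eqref{eq:T} when all $X_i\le Q^4$. Choose primes $p_i\in[Q^{10}/X_i,2Q^{10}/X_i)$ at random, with weights proportional to $1/p_i$ and with $p_1\ne p_2$. For $m=x_1x_2x_3$, the difference $\Phi[mp_1p_2p_3]-\Phi[m]$ involves only moduli $q\le64Q^{30}$ that are divisible by some $p_i$. Each such $q$ has $O(1)$ prime factors of size at least $Q^6$. So by \eqref{eq:gamma} the difference has mean $O(M^2Q^{-5})$. The number $y_i=x_ip_i$ lies in $[Q^{10},4Q^{10})$ and determines $x_i$ and $p_i$. Also $(y_1,y_2)=1$ and $\sum1/p_i\gg1/\log Q$. By positivity,
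\[
T\ll(\log Q)^3\sum_{\substack{Q^{10}\le y_i<4Q^{10}\\(y_1,y_2)=1}}\frac{\Phi[y_1y_2y_3]}{y_1y_2y_3}+M^{-3}\ll\beta^2(\log M)^3.
\]
This proves \eqref{eq:T}.

If $SD\le N^{3/2}$, we sum over $v$ first and bound $\calE(D,S)$ by $O(1)$ sums $T$. Suppose instead that $V=N^2/(SD)<N^{1/2}$. Only $|v|\ll V$ contribute. Put $g=(u,v)$. Since $\Phi\le M^2$, the terms with $|v|\le V/Q$ or $g>Q$ contribute $O(M^2/Q)$. For the other terms we use the injective substitution
\[
(s,t,u,v)\mapsto(gs,gt,u/g,v/g).
\]
We set $(x_1,x_2,x_3)=(u/g,|v|/g,gs)$ and let $gt$ run over all integers. Then $(x_1,x_2)=1$, $x_1x_3\asymp D$ and $x_1x_2x_3\ll DV\le N^{3/2}$. The triple $(x_1,x_2,x_3)$ lies in one of $O(\log^2Q)$ dyadic boxes. So \eqref{eq:T} applies again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
Since $\|\psi^\circ\|_S^2\ll\calE(N,S)$, the first bound follows from Lemma \ref{lem:dom}. For the second, let $\Omega(x)=W(x)-W(2x)$, so that $\int\Omega(x)\,dx/x=0$. Then $G_{\psi^\circ}=\sum_DB_D$, where $D=N,N/2,N/4,\dots$ and
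\[
B_D(\xi)=\frac1N\sum_{x\ge1}\Omega(x/D)\sum_{y\ne0}\psi(xy)e(xy\xi).
\]
Only $D\ge1/11$ occur. We claim that
\begin{equation}\label{eq:BD}
\|B_D\|_{L^1}\ll\frac{MD}N,\qquad\|B_D\|_{L^\infty}\ll\frac{MN}D,\qquad\|B_D\|_{L^2}\ll\beta(\log M)^C.
\end{equation}

For the first two bounds we may replace $\psi(z)$ by $\chi(z/N^2)$, at the cost of a factor $M$. We may also restore the term $y=0$, which contributes $O(D/N)$. By Poisson summation the inner sum becomes
\[
\frac{N^2}x\sum_{b\in\ZZ}\hat\chi\big(N^2(b/x-\xi)\big).
\]
This has $L^1(\TT)$ norm $O(1)$, which gives the first bound. Now collect the fractions $b/x$ that have the same reduced denominator $q\le11D$. Since $\int\Omega(x)\,dx/x=0$, we have $\sum_{q\mid x}\Omega(x/D)/x\ll1/D$. The reduced fractions are $\gg N^{-2}$ apart, and the second bound follows.

As in \eqref{eq:energy}, $\|B_D\|_{L^2}^2$ is the sum over $S$ of
\[
\frac1{N^2}\sum_{\substack{S\le s+t<2S\\(s,t)=1}}\sum_{u\ge1}\sum_{v\ne0}\Phi(stuv)\Omega(su/D)\Omega(tu/D).
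\]
Put $R=\min(S,D/S)$. Each of the four variables has a range of length $\gg R$. We claim that the expression is $O(M^2R^{-1/C})$. To see this, replace $\Phi(z)$ by $\chi(z/N^2)e(\alpha z)$. By the argument for (L) and by (W), either the sum is $O(R^{-1/C})$, or $\alpha stuv$ is $R^{c}$-major for the present ranges, where $c>0$ is as small an absolute constant as we wish. In the latter case the computation in Lemma \ref{lem:asym} applies. Its main term contains the factor $\int\Omega(x)\,dx/x=0$, and the claim follows.

Hence the scales with $R\ge M^C$ contribute $O(M^{-2})$ in total. Each of the other $O(\log M)$ scales contributes $O(\calE(D,S))$. So Lemma \ref{lem:dom} gives the third bound in \eqref{eq:BD}.

Let $\lambda>0$. The terms $B_D$ with $D\ge M^2N/\lambda$ have sum at most $\lambda/3$ in modulus. The terms with $D\le N/(M^3\lambda)$ have a sum of $L^1$ norm $O(M^{-2}/\lambda)$. The remaining $O(\log M)$ terms have a sum of $L^2$ norm $O(\beta(\log M)^C)$. Therefore the set $\{|G_{\psi^\circ}|>\lambda\}$ has measure $\ll\beta^2(\log M)^C\lambda^{-2}$.
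\end{proof}

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:6}

\begin{proposition}\label{prop:main}
Let $E\subseteq J$ have cardinality $\rho|J|>0$, and let $|a|\le1_E$. Then for every $\varepsilon>0$,
\[
\|G_{a\otimes a}\|_{L^{2,\infty}(\TT)}\ll_\varepsilon\rho^{1-\varepsilon}.
\]
\end{proposition}

We may assume that $\varepsilon$ is small and that $N$ is large in terms of $\varepsilon$. Put $\bff=a\otimes a$. By the Cauchy--Schwarz and H\"older inequalities,
\[
\|G_\bff\|_{L^2}^2\le\frac1{N^2}\sum_{y\ne0}\sum_x|\bff(x,y)|^2\tau(x)\tau(|y|)\ll_\varepsilon\rho^{2-\varepsilon}(\log N)^{O_\varepsilon(1)}.
\]
So we may also assume that
\begin{equation}\label{eq:rho}
\rho\ge(\log N)^{-O_\varepsilon(1)}.
\end{equation}

\begin{lemma}\label{lem:sparse}
Assume \eqref{eq:rho}. Then $\|\bff\|_S^2\le\Lambda_S[1_E,1_E,1_I,1_I]\ll_\varepsilon\rho^{2-\varepsilon}$ for every scale $S$.
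\end{lemma}

\begin{proof}
A point $(x,y)=(su,tv)$ arises from at most $\tau'(x)\tau'(|y|)$ terms, where $\tau'$ counts the divisors up to $CS_*$. The mean of each fixed power of $\tau'$ is bounded by a power of $\log(2+S_*)$. So H\"older's inequality gives the bound $\rho^{2-\varepsilon/2}(\log(2+S_*))^{O_\varepsilon(1)}$.

Let $M=\calQ(C\rho^{-2})$. The bound just obtained suffices when $S_*\le2M$. If $S$ is $M$-good, we use Lemma \ref{lem:const}(ii) to compare it with the scale in $[M,2M)$. Any other $S$ lies in $[N^{1/3},N^{2/3}]$. We compare it with a good scale of order $N^{1/4}$, using the exceptional case of Lemma \ref{lem:const}(ii) with $X=\rho^{-2}\log N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Put $X_0=C\rho^{-8}$. Given $X_j$, let $M_j$, $\psi_j$ and $\br_j=\bff-\psi_j^\circ$ be provided by Proposition \ref{prop:approx}, and put $X_{j+1}=M_j^2$. We stop at the first index $K$ with $X_K\ge X_0\log N$. We have $\log M_{j+1}\le(\log X_j)^C$, and $M_K=N^{o(1)}$ by \eqref{eq:rho}.

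For an $M_0$-good scale, Lemma \ref{lem:sparse} gives
\[
\Lambda_S(\psi_0^\circ,\psi_0^\circ)=\Lambda_S(\bff,\bff)-2\operatorname{Re}\Lambda_S(\br_0,\bff)+\Lambda_S(\br_0,\br_0)\ll_\varepsilon\rho^{2-\varepsilon}.
\]
For $j\ge1$ put $\delta_j=\psi_j-\psi_{j-1}$, so that $\delta_j^\circ=\br_{j-1}-\br_j$. For an $M_j$-good scale, \eqref{eq:cs} gives
\[
\Lambda_S(\delta_j^\circ,\delta_j^\circ)\le X_{j-1}^{-1}+X_j^{-1}+2\|\br_j\|_S^*\|\br_{j-1}\|_\otimes\ll X_{j-1}^{-1}.
\]
Now Proposition \ref{prop:weak} shows that
\begin{equation}\label{eq:pieces}
\begin{aligned}
\sup_S\|\psi_0^\circ\|_S+\|G_{\psi_0^\circ}\|_{L^{2,\infty}}&\ll_\varepsilon\rho^{1-\varepsilon},\\
\sup_S\|\delta_j^\circ\|_S+\|G_{\delta_j^\circ}\|_{L^{2,\infty}}&\ll X_{j-1}^{-1/3}.
\end{aligned}
\end{equation}
The space $L^{2,\infty}$ is normable and $X_{j+1}\ge X_j^2$. Hence $\|G_{\psi_K^\circ}\|_{L^{2,\infty}}\ll_\varepsilon\rho^{1-\varepsilon}$. By \eqref{eq:pieces} and Lemma \ref{lem:sparse}, we also have $\|\br_j\|_S\ll_\varepsilon\rho^{1-\varepsilon}$ for all $j$ and $S$.

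It remains to estimate $\|G_{\br_K}\|_{L^2}^2=\sum_S\Lambda_S(\br_K,\br_K)$. We distinguish three kinds of scales.

The $M_K$-good scales contribute $O(X_K^{-1}\log N)=O(\rho^8)$.

For $j<K$, there are $O(\log M_{j+1})$ scales that are $M_j$-good but not $M_{j+1}$-good. For these we write $\br_K=\br_j-\sum_{l>j}\delta_l^\circ$. By \eqref{eq:cs} and \eqref{eq:pieces},
\[
|\Lambda_S(\br_K,\br_K)|\le|\Lambda_S(\br_j,\br_j)|+O_\varepsilon(X_j^{-1/3})\ll_\varepsilon X_j^{-1/3}.
\]
Altogether these scales contribute $\ll_\varepsilon\sum_jX_j^{-1/4}\ll\rho^2$.

Finally, there are $O(\log M_0)$ scales that are not $M_0$-good. Each contributes at most $\|\br_K\|_S^2\ll_\varepsilon\rho^{2-2\varepsilon}$.

Thus $\|G_{\br_K}\|_{L^2}\ll_\varepsilon\rho^{1-2\varepsilon}$. Since $\bff=\br_K+\psi_K^\circ$ and $\varepsilon$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
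It suffices to treat $r<\infty$. Let $a$ be supported on $J$, and put $F(\xi)=\sum a_ne(n^2\xi)$. Separating the even and the odd $n$, we get
\[
|F(\xi)|^2\le2\sum_{n\equiv m\ (\mathrm{mod}\ 2)}a_n\overline{a_m}e\big((n^2-m^2)\xi\big)=2\sum_n|a_n|^2+2NG_{a\otimes a}(4\xi).
\]
So in the situation of Proposition \ref{prop:main} we have $\|F\|_{L^{4,\infty}}\ll_\varepsilon\sqrt N\rho^{1/2-\varepsilon}$.

Now let $\|a\|_r=1$. Split $a$ into the part with $|a_n|\le1$ and the parts with $2^{j-1}<|a_n|\le2^j$, $j\ge1$. The $j$th part is supported on a set of density $O(2^{-jr})$. Since $L^{4,\infty}$ is normable, we obtain
\[
\|F\|_{L^{4,\infty}}\ll_\varepsilon\sqrt N\sum_{j\ge0}2^{j-jr(1/2-\varepsilon)}\ll_r\sqrt N,
\]
provided that $\varepsilon<1/2-1/r$.

In general, the range of summation in the theorem splits into intervals $(10N',11N']$, where the $N'$ form a geometric progression. Each contributes $O_r((N')^{1/2-1/r}\|a\|_{\ell^r})$; for bounded $N'$ this is trivial. These bounds can be summed because $r>2$.
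\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $F=\sum_{n\le N}a_ne(n^2\xi)$ with $|a_n|\le1$, and let $F_0=\sum_{n\le N}e(n^2\xi)$. For $2\le p<4$, Theorem \ref{thm:2} gives
\[
\|F\|_{L^p}\ll_p\sqrt N=\|F_0\|_{L^2}\le\|F_0\|_{L^p}.
\]
For $p=4$ the claim follows from Parseval's identity. For $p>4$, Theorem \ref{thm:2} and the bound $|F|\le N$ give $\|F\|_{L^p}^p\ll_pN^{p-2}$. On the other hand $\|F_0\|_{L^p}^p\gg_pN^{p-2}$, because $|F_0(\xi)|\ge N/2$ for $|\xi|\le1/(10N^2)$.

For a quadratic $P(n)=An^2+Bn+B'$, the polynomial $4AP(n)$ differs from $(2An+B)^2$ by a constant. So Theorem \ref{thm:2} gives the same upper bounds, with constants depending on $P$. The lower bounds hold for the same reasons as above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
Part (i) follows from $N=\|F\|_{L^2}^2\le\|F\|_{L^1}^{1/2}\|F\|_{L^3}^{3/2}$ and Theorem \ref{thm:2}. For (ii), let $F_j$ be the part of $F$ with $2^j\le n<2^{j+1}$. The Littlewood--Paley inequality and Theorem \ref{thm:2} give
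\[
\|F\|_{L^p}^2\ll_p\sum_j\|F_j\|_{L^p}^2\ll_p\sum_{2^j\le N}2^jb_{2^j}^2\ll\sum_{n\le N}b_n^2.\qedhere
\]
\end{proof}

\end{document}
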